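# The critical curve of finitary random interlacements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finitary random interlacements are not monotone in the mean fiber length $T$, and it has been conjectured that they nevertheless have a single phase transition in $T$. We prove this at every intensity in high dimensions, and at all small intensities in every dimension $d\ge4$. The proof rests on an inequality obtained by switching two trajectories. We also prove that there is no infinite cluster on the critical curve, for any $d\ge3$. Finally, we determine the exact asymptotics of the critical intensity in $d=3$, the last open case of a conjecture of Cai and Zhang.

## 1. Introduction

Let $d\ge3$ and $u,T>0$. In Bowen's finitary random interlacements $\mathcal{FI}^{u,T}$ [B], each vertex of $\mathbb Z^d$ emits a Poisson number of simple random walks, with mean $2du/(T+1)$. Each walk is killed with probability $1/(T+1)$ before every step. These walks are the *fibers*. The model *percolates* if the edges they traverse contain an infinite cluster. Let $u_*(T)$ be the critical intensity, and put
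$$T_c^-(u)=\inf\{T:\text{percolation}\},\qquad T_c^+(u)=\sup\{T:\text{no percolation}\}.$$

### Previous results

- Procaccia, Ye and Zhang [PYZ] proved that $0<T_c^-\le T_c^+<\infty$.
- Cai, Xiong and Zhang [CXZ] showed that the model is not stochastically monotone in $T$, and conjectured that $T_c^-=T_c^+$. Cai and Zhang [CZ1] proved this for large $u$, where the transition occurs in the monotone range $T\le1$. The conjecture is still listed as open in [BCLRZ].
- Cai, Procaccia and Zhang [CPZ] proved that the transition in $u$ is sharp and that $u_*$ is continuous.
- Cai and Zhang [CZ2] found the order of $u_*(T)$ as $T\to\infty$ and conjectured that the prefactor converges. Bi, Cai, Li, Ráth and Zhang [BCLRZ] proved this for $d\ge4$. For $d=3$ they announce upper and lower bounds by two continuum thresholds that are not known to be equal.
- Absence of percolation at criticality was recently proved for Bernoulli percolation [KN, Le, O] and for fast-decaying long-range percolation [Pei].

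### New results

**Theorem 1.** The function $u_*$ is strictly decreasing in each of the following cases.

(a) For every $d\ge3$: on $(0,1]$, and on every interval on which $4d\,u_*(T)<e\log(1+1/T)$.

(b) For every $d\ge d_0$, where $d_0$ is an absolute constant: on all of $(0,\infty)$.

(c) For every $d\ge4$: on $[T_0(d),\infty)$, for some $T_0(d)<\infty$.

**Theorem 2.** For all $d\ge3$ and $T>0$, $\mathcal{FI}^{u_*(T),T}$ almost surely has no infinite cluster.

The function $u_*$ is continuous and positive. It tends to $\infty$ at $0$ and to $0$ at $\infty$. The two theorems therefore give the following.

**Corollary.** Suppose that $d\ge d_0$ and $u>0$, or that $d\ge4$ and $u$ is small enough. Then there is $T_c\in(0,\infty)$ such that $\mathcal{FI}^{u,T}$ percolates if and only if $T>T_c$.

For the last result, start a standard Brownian motion from each point of a Poisson process of intensity $\lambda$ in $\mathbb R^3$, and run it for an independent $\mathrm{Exp}(1)$ time. (The version with fixed lifetime was studied in [EMP].) Let $\lambda_c$ be the critical intensity for the intersection graph of these paths to have an infinite component.

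**Theorem 3.** We have $0<\lambda_c<\infty$, and the Brownian model does not percolate at $\lambda_c$. For $d=3$,
$$\lim_{T\to\infty}\sqrt T\,u_*(T)=\frac{\sqrt3}{2}\lambda_c,\qquad\text{and hence}\qquad \lim_{u\to0}u^2\,T_c^\pm(u)=\frac34\lambda_c^2 .$$

The equality $T_c^-=T_c^+$ remains open at intermediate $u$ when $4\le d<d_0$, and at small and intermediate $u$ when $d=3$. We do not compute $d_0$.

## 2. Preliminaries

Put
$$v=2du,\qquad v_*=2du_*,\qquad \kappa=\frac1{T+1},\qquad s=1-\kappa .$$
A finite nearest-neighbor path $\gamma$ has $|\gamma|$ steps and weight $w(\gamma)=(s/2d)^{|\gamma|}$. We often identify a path with its vertex set. The killed walk $\eta$ from $x$ has law $P_x(\eta=\gamma)=\kappa w(\gamma)$. The fibers form a Poisson process $\omega$ of intensity $v\nu$, where $\nu(\gamma)=\kappa^2w(\gamma)$.

The measure $\nu$ is invariant under time reversal. If $\gamma$ is cut at a vertex $x$ into $\gamma'$ followed by $\gamma''$, then
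$$\nu(\gamma)=P_x(\eta=\text{reversal of }\gamma')\,P_x(\eta=\gamma'').\tag{2.1}$$
In particular $\nu$ has the Markov property: after a stopping time, the rest of the path is a fresh killed walk.

We write $X$ for the unkilled walk, $p_n$ for its transition kernel and $\mathrm{Cap}$ for its capacity. Let $G=\sum_{n\ge0}s^np_n$. The cluster of $x$, which always contains $x$, is $\mathcal C(x)$.

We use the Harris and BK inequalities, the Mecke formula, standard random walk estimates, and the following results.

**(I1)** [CZ1, CPZ] The function $v_*$ is finite, positive and continuous. For $v<v_*$, the radius of $\mathcal C(0)$ has an exponential tail.

**(I2)** [CZ2] For $d=3$, $u_*(T)\asymp T^{-1/2}$ as $T\to\infty$.

**(I3)** [BCLRZ, whose $u$ is our $v$] Let $L_4(T)=\log T$, and $L_d=1$ for $d\ge5$. For $d\ge4$, the limit $\mathfrak c_d=\lim_n L_d(n)\,E\,\mathrm{Cap}(X[0,n])/n$ exists and is positive, and $2v_*T\mathfrak c_d/L_d(T)\to1$ as $T\to\infty$.

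**(I4)** *Gluing.* Let the hyperedges of a finite hypergraph be open independently, with arbitrary probabilities in $[0,1]$. If $P(x\nleftrightarrow W)\le\varepsilon$ for all $x\in\mathcal A$, then $P(o\leftrightarrow\mathcal A,\ o\nleftrightarrow W)\le\varepsilon$ for every vertex $o$. This is the hypergraph form of the Kozma–Nitzan conjecture [KN], first proved for graphs in [Le]. See [O, §2] for this form. It is not used for Theorem 1.

**(I5)** [GM, Lemma 1] Explore $\mathbb Z^2$ by examining each site at most once, and going on to the neighbors of successful sites. If each examination succeeds with conditional probability at least $0.9$, then with positive probability there are infinitely many successes.

Let $\chi(v,T)=E|\mathcal C(0)|$. By (2.1), $\sum_{y\ne0}\nu(0,y\in\gamma)\le2T$. The BK inequality then gives
$$\chi(v+\delta,T)\le\chi(v,T)\sum_{k\ge0}\big(2\delta T\chi(v,T)\big)^k .$$
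Taking $v=0$ shows that $v_*\ge1/(2T)$. Together with (I1), the bound also shows that
$$\chi(v,T)<\infty\iff v<v_*(T).\tag{2.2}$$

## 3. A switching inequality

As in [AG], we locate the critical curve by comparing two derivatives.

**Lemma 3.1.** Let $I\subset(0,\infty)$ be a compact interval. Suppose that for some $c,C>0$,
$$T\partial_T\chi\ge c\,v\partial_v\chi-C\chi\qquad(T\in I,\ v<v_*(T)).$$
Then $T^cv_*(T)$ is nonincreasing on $I$.

*Proof.* Take $T_1\in I$ and $v_1<v_*(T_1)$, and put $v(T)=v_1(T_1/T)^c$. Suppose this curve meets the critical curve at a point of $I$ below $T_1$, and let $T_2$ be the largest such point. On $(T_2,T_1]$ the hypothesis gives $\chi(v(T),T)\le\chi(v_1,T_1)(T_1/T)^C$. The function $\chi$ is an increasing limit of continuous functions, hence lower semicontinuous. So $\chi(v_*(T_2),T_2)<\infty$, contradicting (2.2). Now let $v_1\uparrow v_*(T_1)$. ∎

Assume $v<v_*$. For a function $\Phi$ of two disjoint sets $A,B$, write
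$$\langle\Phi\rangle=\sum_{z}E\big[\Phi(\mathcal C(0),\mathcal C(z));\,0\nleftrightarrow z\big].$$
If $\Phi$ is translation invariant, exchanging its arguments does not change $\langle\Phi\rangle$. Since $T\partial_T\log\nu(\gamma)=\kappa(|\gamma|-2T)$, Russo's formula reads
$$\begin{aligned}v\partial_v\chi&=v\big\langle\nu(\gamma\text{ meets }A\text{ and }B)\big\rangle,\\ T\partial_T\chi&=v\kappa\big\langle\nu(|\gamma|-2T;\ \gamma\text{ meets }A\text{ and }B)\big\rangle.\end{aligned}\tag{3.1}$$
These identities are elementary when only finitely many paths are allowed, and they extend by dominated convergence. Indeed, by (I1), the intensities near a subcritical point are all bounded by those of one subcritical model. The pivotal probabilities of $\gamma$, summed over $z$, are then at most $\sum_{x,y\in\gamma}P(0\leftrightarrow x)\chi$ computed in that model. This is summable against $(1+|\gamma|)\nu(\gamma)$.

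A *crossing* is a path $\xi$ from $B$ to $A$ whose intermediate vertices avoid $A\cup B$. Let $x_\xi$ be its last vertex. With $H$ the hitting time of $B$ by the unkilled walk, put
$$\varphi(x)=P_x(\eta\text{ avoids }B),\qquad\psi(x)=E_x[Hs^H;\,H<\infty].$$
Maximizing $ns^n$ over $n$ gives
$$\psi\le\beta:=\frac1{e\log(1+1/T)} .$$
Summing over crossings, define
$$S_0=\Big\langle\sum_\xi w(\xi)\Big\rangle,\qquad S_1=\Big\langle\sum_\xi w(\xi)\,|\xi|\,\varphi(x_\xi)\Big\rangle .$$
Both are finite by the BK inequality.

**Lemma 3.2.** We have $v\partial_v\chi\le2vS_1$ and $T\partial_T\chi\ge2v\kappa(S_1-\beta S_0)$. Also $T\partial_T\chi\ge\kappa(1-T)\,v\partial_v\chi$.

*Proof.* Let $\sigma$ be the first time at which $\gamma$ has met both sets. The part after $\sigma$ has mean length $T$, so in (3.1) we may replace $|\gamma|-2T$ by $\sigma-T$. The last claim follows from $\sigma\ge1$.

By symmetry we may restrict to $\gamma_\sigma\in B$ and multiply by $2$. The reversal of $\gamma[0,\sigma]$ then consists of a crossing $\xi$ followed by a path $\gamma'$ that avoids $B$. Its mass is $w(\xi)P_{x_\xi}(\eta=\gamma')$. By the Markov property at $H$,
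$$E_x[\,|\eta|-T;\ \eta\text{ avoids }B]=-E_x[\,|\eta|-T;\ \eta\text{ meets }B]=-\psi(x).$$
Therefore
$$v\partial_v\chi=2v\Big\langle\sum_\xi w(\xi)\varphi(x_\xi)\Big\rangle,\qquad T\partial_T\chi=2v\kappa\Big\langle\sum_\xi w(\xi)\big(|\xi|\varphi(x_\xi)-\psi(x_\xi)\big)\Big\rangle .$$
The first two claims follow. ∎

It remains to show that crossings are long on average. A crossing normally ends on a fiber of $A$. If we delete that fiber and let the crossing continue along it, we get a crossing of the new configuration with a marked time. A crossing $\xi$ offers only $|\xi|$ times to mark, so the crossings must be long to accommodate all the mass.

For a path $\xi$ with $n$ steps, let
$$f(\xi)=\sum_{i=1}^{n}\mathbf 1\{\xi[0,i)\cap\xi[i,n]=\emptyset\}\;P_{\xi_i}\big(\eta\text{ avoids }\xi[0,i]\text{ at all times}\ge1\big).$$
Note that $f(\xi)\le|\xi|$.

**Lemma 3.3 (switching).**
$$S_0\le T\chi+2v\Big\langle\sum_\xi w(\xi)f(\xi)\varphi(x_\xi)\Big\rangle\le T\chi+2vS_1 .$$

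*Proof.* Crossings that end at $0$ contribute at most $\chi\sum_{n\ge1}s^n=T\chi$.

Let $\zeta$ be a crossing with $i$ steps that ends at $x\ne0$. The last fiber $\alpha$ of a shortest chain of fibers from $0$ to $x$ contains $x$, and it meets the cluster of $0$ in $\omega-\delta_\alpha$. Since $\alpha\subset A$, it avoids $B\cup\zeta[0,i)$, and deleting it does not change $B$. By the Mecke formula, these crossings contribute at most
$$v\Big\langle\sum_\zeta w(\zeta)\,\nu\big(\alpha\text{ contains }x,\text{ meets }A,\text{ and avoids }B\cup\zeta[0,i)\big)\Big\rangle .$$
Here $\zeta$ now ranges over paths with $i\ge1$ steps that start in $B$, do not return to $B$, and satisfy $\zeta[0,i)\cap A=\emptyset$. Again $x=\zeta_i$.

Either $\alpha$ or its reversal meets $A$ at or after its first visit to $x$. Cutting at that visit and using (2.1), the $\nu$-measure above is at most
$$2\,P_x\big(\eta\text{ avoids }\zeta[0,i]\text{ at all times}\ge1\big)\;P_x\big(\eta\text{ meets }A\text{ and avoids }B\cup\zeta[0,i)\big).$$
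Stop the second walk at its first visit to $A$ and append the stopped path to $\zeta$. This gives a crossing $\xi$ with a marked time $i$ such that $\xi[0,i)\cap\xi[i,|\xi|]=\emptyset$. The pair $(\xi,i)$ determines both pieces, and their weights multiply to $w(\xi)$. The rest of the second walk contributes at most $\varphi(x_\xi)$. Summing over $i$ gives $f(\xi)$. ∎

**Proof of Theorem 1(a).** If $2v\beta<1$, Lemmas 3.2 and 3.3 give
$$T\partial_T\chi\ge\kappa(1-2v\beta)\,v\partial_v\chi-2v\beta\chi .$$
The hypothesis of the theorem says that $2v_*\beta<1$. So Lemma 3.1 applies on every compact subinterval. On $(0,1)$ use the last claim of Lemma 3.2 instead, and include $T=1$ by continuity. ∎

## 4. Proof of Theorem 1(b) and (c)

### 4.1 High dimensions

For $T\ge1$ we have $eT\log(1+1/T)\ge e\log2>1$. So part (b) follows from part (a) and the next lemma.

**Lemma 4.1.** $\displaystyle\limsup_{d\to\infty}\ \sup_{T\ge1}\ 2v_*T\le1$.

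*Proof.* We use the lifting argument of Benjamini and Schramm [BS]. Let $\pi$ be a homomorphism from $\mathbb Z^d$ onto a group $\Gamma$. Define a model on $\Gamma$ in which a path is a starting point together with a sequence of $n$ steps $\pm e_j$, acting through $\pi$. Such a path has intensity $v\kappa^2(s/2d)^n$.

If this model percolates, so does the model on $\mathbb Z^d$. To see this, explore the cluster of $0$ in $\Gamma$, keeping for each discovered vertex $x$ a lift $\tilde x\in\mathcal C(0)$. Give each unexamined path through $x$ the state of the lift that is at $\tilde x$ when the path first visits $x$. Distinct paths have distinct lifts with the same intensities, so the exploration has the correct law.

It suffices to treat sequences $(d,T)$ with $d\to\infty$ along which $T$ converges in $[1,\infty]$.

*Case 1: $T\to\infty$.* Fix a multiple $D$ of $5$. Send $\lfloor d/D\rfloor$ unit vectors to each unit vector of $\mathbb Z^D$, and the remaining ones to $0$. Erasing null steps gives the model on $\mathbb Z^D$ with mean length $(1-o(1))T$ and the same density $v\kappa$ of starting points. By (I3), $\limsup2v_*T\le1/\mathfrak c_D$.

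Count each vertex of $X[0,n]$ at its last visit in the formula for the capacity. A union bound then gives $\mathfrak c_D\ge1-2\sum_{n\ge1}np_n(0)$. Here $p_n(0)\le1/(2D)$, and $p_n(0)\le Cn^{-5/2}$ by projection onto $\mathbb Z^5$. Hence $\mathfrak c_D\to1$ as $D\to\infty$, which settles this case.

*Case 2: $T$ has a finite limit.* We compare with a branching random walk, as in [Pen]. Let $T,\kappa,s$ now denote the limiting values, and fix $v$ with $2vT>1$. Choose $R$ such that
$$\mu:=v\kappa^2\sum_{0\le j,k\le R}(j+k)s^{j+k}>1 .$$
Let $m=\lfloor d/2\rfloor$ and $\Gamma=\mathbb Z^2\times\mathbb Z/m\mathbb Z$. Send $e_j\mapsto(e_1,j)$ and $e_{m+j}\mapsto(e_2,j)$ for $1\le j\le m$, and a spare unit vector to $0$. After erasing null steps, a fiber is a planar walk whose vertices carry independent uniform labels.

To *process* a discovered vertex $x$, examine the paths that have at most $R$ steps on each side of a visit to $x$, and whose other vertices are distinct and undiscovered. The vertices of those that are present become discovered. No path is examined twice.

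Suppose the number of discovered vertices above each point of $\mathbb Z^2$ is bounded. Then labels collide with probability $O(1/m)$. So the planar positions of the new vertices are within $o(1)$, in total variation, of the offspring of a fixed branching random walk. Its mean offspring measure is symmetric and finitely supported, charges the four neighbors, and has mass $\mu$.

For some odd $t$, a particle therefore has on average at least two descendants of generation $t$ at each neighboring site. By the law of large numbers, there are $J$ and $J'$ such that the following has probability at least $0.99$: starting from $J$ particles at one site, there are at least $J$ particles of generation $t$ at each of the four neighbors, and at most $J'$ particles in all up to generation $t$.

Start with $J$ vertices above the origin. To examine a site, process its $J$ reserved vertices for $t$ generations, aborting once more than $J'$ vertices are found. On success, reserve $J$ unprocessed vertices for each neighbor. Each examination stays within distance $Rt$, and each site is examined at most once. Hence the number of discovered vertices above any point is bounded independently of $d$. For large $d$, every examination succeeds with conditional probability at least $0.9$. By (I5), $v_*\le v$. ∎

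### 4.2 Long fibers in dimension $d\ge4$

Fix $d\ge4$ and let $T\to\infty$. All estimates are uniform in $v<v_*$. We use the first inequality of Lemma 3.3. Put $r=\lfloor\sqrt T\rfloor$ and $\ell=\lfloor T^{0.9}\rfloor$. For three independent walks from $0$, let
$$q=P\big(X^1[1,r]\cap(X^2[0,r]\cup X^3[0,r])=\emptyset,\ \ 0\notin X^2[1,r]\big).$$

*Step 1: the size of $q$.* Let $n=\lfloor r/\log^2r\rfloor$ and $K=X[0,n]$. Consider
$$\sum_{x\in K}P_x(\text{no return to }K\text{ within }r\text{ steps}).$$
Counting each vertex at its last visit shows that this sum has mean at least $(n+1)q$. On the other hand, it is at most $\mathrm{Cap}(K)+(n+1)^2\sum_{j>r}\|p_j\|_\infty$. Thus $q\le(1+o(1))\mathfrak c_d/L_d(r)$. Since $L_d(T)\le(2+o(1))L_d(r)$, (I3) gives
$$2vT\,(q+\log^{-2}T)\le2+o(1),\qquad v\ell=o(1).\tag{4.1}$$

*Step 2: bad blocks are rare.* Call a path with $\ell$ steps *bad* if $f>\ell(q+\log^{-2}T)$. For $r\le i\le\ell-r$, the $i$-th term of $f(X[0,\ell])$ is at most $\kappa r+f_i$. Here $f_i\in[0,1]$ is obtained by looking only at $X[i-r,i+r]$ and replacing $\eta$ by $r$ unkilled steps, so $f_i$ has mean $q$.

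Within each residue class of $i$ modulo $2r$, the $f_i$ are independent. Hoeffding's inequality for each class gives $P(X[0,\ell]\text{ is bad})\le e^{-T^{1/3}}$ for large $T$. With $N=\lceil T\rceil$, it follows that
$$P\big(X[0,\ell]\text{ is bad},\,X_\ell=z\big)\le e^{-T^{1/3}/2}\,p_\ell(z)^{1/2}\le e^{-T^{1/4}}\big(s^Np_N+s^{N+1}p_{N+1}\big)(z).\tag{4.2}$$
The last step uses $\ell=o(N)$ and the Gaussian bounds
$$p_\ell(z)\le Ce^{-c|z|^2/\ell},\qquad (p_N+p_{N+1})(z)\ge cN^{-d/2}e^{-C|z|^2/N}\qquad(|z|_1\le\ell).$$

*Step 3: bad blocks in crossings.* Cut a crossing $\xi$ into blocks of $\ell$ steps and a shorter remainder. Let $b(\xi)$ be the number of bad blocks. Since $f$ is subadditive under concatenation,
$$f(\xi)\le(q+\log^{-2}T)|\xi|+\ell\, b(\xi)+\ell .\tag{4.3}$$
For any disjoint $A,B$, the bound (4.2) and the inequality $G*(s^np_n)\le G$ give
$$\sum_\xi w(\xi)b(\xi)\le2e^{-T^{1/4}}\sum_{y\in B,\,x\in A}(G*G)(x-y).$$
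The last sum equals $\sum_\gamma(|\gamma|+1)w(\gamma)$ over all paths $\gamma$ from $B$ to $A$. Every such path contains a crossing. Summing freely over the parts before and after it bounds the sum by $CT^3\sum_\xi w(\xi)|\xi|$. Since $\varphi\ge\kappa$ on $A$,
$$\Big\langle\sum_\xi w(\xi)b(\xi)\Big\rangle\le CT^4e^{-T^{1/4}}S_1 .\tag{4.4}$$

*Conclusion.* Insert (4.1), (4.3) and (4.4) into Lemma 3.3. This gives
$$(1-o(1))S_0\le T\chi+(2+o(1))S_1/T .$$
Now $\beta\sim T/e$ and $2/e<3/4$. So for large $T$ we have $\beta S_0\le\frac34S_1+T^2\chi$. By Lemma 3.2,
$$T\partial_T\chi\ge\tfrac\kappa4\,v\partial_v\chi-2vT\chi .$$
Lemma 3.1 completes the proof of Theorem 1(c). ∎

## 5. A finite-size criterion

Fix $d\ge3$. Put $a=\lceil\sqrt T\rceil$ and $\Lambda_n=[-na,na]^d\cap\mathbb Z^d$. The *root* of a path is its starting point, and diameters are taken in the sup norm.

Consider a sequence of parameters $(v_i,T_i)$ along which $v\kappa a^d$ is bounded. We suppress the index $i$. The intensities $v\nu(\gamma)$ of single paths are then bounded by a constant $C_0$. Since $P_0(\operatorname{diam}\eta>ta)\le Ce^{-ct}$ uniformly in $T$, we also have
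$$v\nu(\gamma\text{ meets }\Lambda_n,\ \operatorname{diam}\gamma>ra)\le Cn^de^{-cr}\qquad(n,r\ge1).\tag{5.1}$$
From now on $\eta$ is independent of $\omega$.

**Proposition 5.1.** Suppose that for every $\varepsilon>0$ there are $p>0$ and $n_0$ with the following property. For each $N$ and all large $i$, there is a set $\mathcal E$ of paths from $0$, contained in $\Lambda_{n_0}$, such that
$$P_0(\eta\in\mathcal E)\ge p,\qquad P(\eta\nleftrightarrow\Lambda_N^c\mid\eta\in\mathcal E)\le\varepsilon .$$
Then the model percolates for all large $i$.

The proof follows the architecture of Grimmett–Marstrand [GM] and Kozma–Nitzan [KN]. Their seeds are fully open boxes, whose probability would vanish as $T\to\infty$. Our seeds are single fibers, and the Markov property produces them at a rate that is uniform in $T$.

Let $n$ be a perfect square and $r=\sqrt n$. *Eventually* means: for all large $n$, and then for all $i\ge i_0(n)$. A path is *short* if its diameter is at most $ra$. A *face* of $\Lambda_m$ is one of the $d2^d$ images of $\{ma\}\times[0,ma]^{d-1}$ under the symmetries of the cube.

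Let $m\in\{n,6n\}$ and let $F$ be a face of $\Lambda_m$. An *$(F,\varepsilon)$-seed* is a path from $0$, contained in $\Lambda_n$, that is joined to $F$ with probability at least $1-\varepsilon$ by short fibers meeting $\Lambda_m$.

**Lemma 5.2.** For every $\varepsilon>0$ there is $p>0$ such that, eventually, $P_0(\eta\text{ is an }(F,\varepsilon)\text{-seed})\ge p$ for every such face $F$.

*Proof.* Apply the hypothesis with a small $\varepsilon_1$ and $N=6n$. By (5.1), conditionally on $\eta\in\mathcal E$, short fibers meeting $\Lambda_m$ join $\eta$ to $\partial\Lambda_m$ with probability at least $1-2\varepsilon_1$. So at least half of the mass of $\mathcal E$ consists of paths for which this fails with probability at most $4\varepsilon_1$. By the Harris inequality, each such path misses some particular face with probability at most $(4\varepsilon_1)^{1/(d2^d)}\le\varepsilon$. By symmetry, the probability that $\eta$ is an $(F,\varepsilon)$-seed is the same for all faces $F$ of $\Lambda_m$. The claim follows. ∎

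A *local model* uses only the short paths rooted in a finite set $U$. The states of the paths rooted in some subset of $U$ are fixed arbitrarily, and the others are distributed as in $\omega$. A set is *fresh* if it lies in $U$ and avoids both that subset and the origin. Grouping paths by their vertex sets turns a local model into a finite hypergraph model, so (I4) applies to it.

**Lemma 5.3.** For every $\varepsilon>0$ there is $K$ such that the following holds eventually, in every local model. Let $W$ be a box of diameter at most $n^2a$ such that $W+\Lambda_{3n}$ is fresh. Let $W'$ be a set such that each $z\in W+\Lambda_{Kr}$ satisfies $z+F_z\subset W'$ for some face $F_z$ of $\Lambda_n$. Then
$$P(0\nleftrightarrow W')\le P(0\nleftrightarrow W)+\varepsilon .$$

*Proof.* Choose $R$ with $e^{-R}\le\varepsilon/4$, and then $\delta$ with $(R+C_0+1)\delta\le\varepsilon/2$. Take $p$ from Lemma 5.2 for the error $\delta^2$. Put
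$$L=(R+1)/p,\qquad J=\lceil4e^L/\varepsilon\rceil,\qquad K=3J+1,$$
and take $n$ so large that $Kr\le n$.

*Finding a layer with many contacts.* For $0\le j\le J$, let $W_j=W+\Lambda_{3jr}$. Let $\mathcal F_j$ be generated by the fibers rooted outside $W_j$, and let $\mathcal C_j$ be the cluster of $0$ that they form. Let $Z_j$ be the total intensity of the short paths that are rooted in $W_j$ and meet $\mathcal C_j$. Let $D_j$ be the event that one of these paths is present.

For $j\ge1$ all these paths are rooted outside $W_{j-1}$, so $D_j\in\mathcal F_{j-1}$. Also $\{0\leftrightarrow W\}\subset D_j$, and $P(D_j^c\mid\mathcal F_j)=e^{-Z_j}$. Hence
$$e^{-L}P(0\leftrightarrow W,\ Z_j\le L)\le P(D_J\cap\dots\cap D_{j+1}\cap D_j^c).$$
The events on the right are disjoint. So we can fix $j\ge1$ with $P(0\leftrightarrow W,\,Z_j\le L)\le\varepsilon/4$.

*Attaching seeds.* Call a short path $\gamma$ rooted in $W_j$ *good* if its vertex set satisfies $P(\gamma\nleftrightarrow W')\le\delta^2$. Suppose $Z_j>L$. The paths rooted in $W_j$ whose first visit to $\mathcal C_j$ is at some $z\in W+\Lambda_{Kr}$ have intensity more than $L$. By the Markov property, a fraction at least $p$ of them continue as a translate of an $(F_z,\delta^2)$-seed.

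Those of them that are short are good, because $z+\Lambda_{2n}$ is fresh. The others have intensity at most $1$, by (5.1). We can therefore choose an $\mathcal F_j$-measurable family $\mathcal S$ of good paths meeting $\mathcal C_j$, with total intensity in $[R,R+C_0]$.

*Gluing.* Let $\mathcal G$ be generated by the fibers rooted in $W_j$. It is independent of $\mathcal F_j$. Put
$$\mathcal A=\{x:P(x\nleftrightarrow W'\mid\mathcal G)\le\delta\}.$$
For good $\gamma$, the event $\{P(\gamma\nleftrightarrow W'\mid\mathcal G)>\delta\}$ has probability at most $\delta$ and does not depend on the state of $\gamma$. If this event fails and $\gamma$ is present, then $\gamma\subset\mathcal A$. Applying this to the paths of $\mathcal S$ gives
$$P(0\nleftrightarrow\mathcal A)\le P(0\nleftrightarrow W)+\varepsilon/4+e^{-R}+(R+C_0)\delta .$$
Finally, (I4) applied conditionally on $\mathcal G$ gives $P(0\leftrightarrow\mathcal A,\,0\nleftrightarrow W')\le\delta$. ∎

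For the rest of the proof of Proposition 5.1, the unit of length is $na$. A *block* is a box with integer corners and all sides at least $2$. Two blocks are *adjacent* if they differ by moving one side by one unit.

**Lemma 5.4.** For every $k$ and $\varepsilon>0$, the following holds eventually, in every local model. Let $V_0,\dots,V_{k'}$, with $k'\le k$, be successively adjacent blocks of diameter at most $k$ whose $4$-neighborhoods are fresh. Then
$$P(0\nleftrightarrow V_{k'}+[-1,1]^d)\le P(0\nleftrightarrow V_0)+\varepsilon .$$

*Proof.* Apply Lemma 5.3, with error $\varepsilon/k$, to $W=V_t+\Lambda_{tKr}$ and $W'=V_{t+1}+\Lambda_{(t+1)Kr}$. Take $n$ with $kKr\le n$. We check the condition on faces. Let $z\in W+\Lambda_{Kr}$. In the moved coordinate $j$, one of $z_j\pm1$ lies in the corresponding side of $W'$. In every other coordinate $j$, one of $[z_j-1,z_j]$ and $[z_j,z_j+1]$ does. This gives $F_z$. ∎

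**Proof of Proposition 5.1.** Let $\varepsilon=1/100$, and choose $J$ with $(1-\varepsilon/2)^J\le\varepsilon/2$. We use Lemma 5.4 with error $\varepsilon/2$ and a bound $k$ depending only on $J$ and $d$. We may assume that short paths have diameter at most $1/10$.

*Geometry.* The *sites* are the points of $b\mathbb Z^2\times\{0\}^{d-2}$, where $b=10J+60$. For a site $c$, put
$$Q_c=c+[-20,20]^d,\qquad O_c=c+[-2,2]^d .$$
For a directed edge $(c,c')$ use coordinates $(t,y)$ centered at $c$, with $t$ pointing to $c'$ and $|y|$ the sup norm. Define
$$\begin{aligned}E&=\{20<t<b-20,\ |y|\le10\},\\ N_j&=\{20<t\le20+10j,\ |y|\le5\}&&(0\le j\le J+1),\\ Y_j&=\{15+10j\le t\le17+10j,\ |y|\le6\}&&(1\le j\le J).\end{aligned}$$
The cubes $Q_c$ and the corridors $E$ of different undirected edges are all disjoint.

To *reveal* a region is to reveal the short fibers rooted in it. Suppose that a region $U$ has been revealed and $Q_{c'}$ has not. Call $(c,c')$ *live* if, given the fibers rooted in $U$, the fibers rooted in $U\cup E\cup Q_{c'}$ join $0$ to $O_{c'}$ with probability at least $1-\varepsilon$. An edge stays live when regions outside $E\cup Q_{c'}$ are revealed.

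*Start.* Declare all short paths rooted in $Q_0$ to be present. This changes only a finite region, so it does not affect the existence of an infinite cluster. Take a neighboring site $c_1$. Lemma 5.2 with $m=6n$ provides a seed, which we translate to the point $(19,0)$. It lies in $Q_0$ and is joined to $Y_1$ with probability at least $1-\varepsilon/2$. Lemma 5.4, applied from $Y_1$ to $c_1+[-1,1]^d$, shows that $(0,c_1)$ is live. Declare $0$ examined and $c_1$ *pending*.

*Examining a pending site $c$.* Reveal $Q_c$ and the rest of its live incoming corridor. Let $U$ be the whole region revealed so far. For each neighbor $c'$ that is neither pending nor examined, reveal $N_0,N_1,\dots,N_{J-1}$ in turn. Stop as soon as $(c,c')$ is live with respect to $U\cup N_j$.

The site $c$ is *successful* if the revealed fibers join $0$ to $O_c$ and all these edges become live. In that case their endpoints become pending. Note that $Q_c$ and the outgoing corridors used here were unrevealed before $c$ was examined.

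*Probability of success.* Condition on the history before $c$ is examined, and fix one outgoing edge. Let $R_j$ be the event that the fibers rooted in $U\cup N_j$ join $0$ to $Y_j$.

Apply Lemma 5.4 inside $Q_c\cup N_{J+1}$, from $O_c$ to the block $\{20+10J\le t\le22+10J,\ |y|\le1\}$. It shows that, with probability at least $1-3\varepsilon/2$, the fibers rooted in $U\cup N_{J+1}$ join $0$ to the $1$-neighborhood of that block.

This event implies every $R_j$. Indeed, follow a connecting path until it first enters
$$\{15+10j\le t\le10J+31,\ |y|\le6\}.$$
Of the available fibers, only those rooted in $N_{J+1}$ meet this region, so the path enters through $Y_j$. Fibers rooted in $N_{J+1}\setminus N_j$ lie entirely inside the region, so none has been used up to that point.

Next, condition also on the fibers rooted in $U\cup N_{j-1}$. Lemma 5.4 applies from $Y_j$ to $c'+[-1,1]^d$. It shows that the edge is live if the conditional probability of $R_j$ is at least $1-\varepsilon/2$. So, as long as the edge is not live, each successive $R_j$ has conditional probability below $1-\varepsilon/2$. The edge therefore fails to become live with probability at most
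$$3\varepsilon/2+(1-\varepsilon/2)^J\le2\varepsilon .$$

There are at most three outgoing edges. Hence $c$ is successful with conditional probability at least $1-7\varepsilon>0.9$. By (I5), which is unaffected by removing the single site $0$, the cluster of $0$ is infinite with positive probability. ∎

**Proof of Theorem 2.** Suppose the model percolates at $(v_*,T)$, and take $v_i\uparrow v_*$ strictly, with $T_i=T$. Given $\varepsilon$, ergodicity provides $n_0$ with $P_{v_*}(\Lambda_{n_0}\nleftrightarrow\infty)<\varepsilon$. Let $\mathcal E$ consist of one path from $0$ with vertex set $\Lambda_{n_0}$. The event $\{\Lambda_{n_0}\leftrightarrow\Lambda_N^c\}$ depends on a family of paths of finite total intensity, so its probability is continuous in $v$. Proposition 5.1 now gives percolation at some $v_i<v_*$, a contradiction. ∎

## 6. Three dimensions

### 6.1 A lower bound that is uniform in $T$

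Let $\theta(v,T)=P(\eta\leftrightarrow\infty)$.

**Lemma 6.1.** For all $d\ge3$, $T>0$ and $t>0$, we have $\theta(e^tv_*,T)\ge t/(4+2t)$.

*Proof.* We prove an Aizenman–Barsky inequality [AB] with absolute constants. Work first on a finite torus. Mark each vertex independently with probability $1-e^{-h}$, and let $M=M(v,h)$ be the probability that $\eta$ is joined to a mark. We claim that
$$M\le2M^2+(e^h-1)\partial_hM+4M\,v\partial_vM.\tag{6.1}$$
Suppose $\eta$ is joined to a mark. By Menger's theorem, either there are two connections sharing no fiber and no mark, or there is a last pivotal mark or fiber.

*Two disjoint connections.* By the BK inequality, this has probability at most $P(\eta\text{ meets }B\text{ and }B')$. Here $B,B'$ are independent copies of the set of vertices joined to a mark. The Markov property at the first visit to one of these sets bounds the probability by $2M^2$.

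*A pivotal mark.* The cluster then contains exactly one mark. This has probability $(e^h-1)\partial_hM$.

*A last pivotal fiber $\gamma$.* After $\gamma$ is deleted, the cluster $A$ of $\eta$ is unmarked. Moreover $\gamma$ meets $A$ and has two disjoint connections to marks that avoid $A$. By the Mecke formula and the BK inequality, this has probability at most
$$vE\big[\nu(\gamma\text{ meets }A,B\text{ and }B');\ A\text{ unmarked}\big].$$
Here, given $A$, the sets $B,B'$ are independent copies of the set of vertices joined to a mark off $A$.

Choose a visiting time for each of the three sets. The earliest or the latest belongs to $B$ or $B'$. So, up to reversing $\gamma$ and exchanging $B$ with $B'$, the path visits $B'$ at or after the first time it has met both $A$ and $B$. A killed walk from any vertex meets $B'$ with probability at most $M$. The last display is therefore at most
$$4M\,vE\big[\nu(\gamma\text{ meets }A\text{ and }B);\ A\text{ unmarked}\big]=4M\,v\partial_vM .$$
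This proves (6.1).

Divide (6.1) by $M$, and integrate against $\frac{dv}v\frac{dh}{e^h-1}$ over $[v_0,v_1]\times[h_0,h_1]$, where $v_0>v_*$. With $\tau=\log(v_1/v_0)$ and $I=\int_{h_0}^{h_1}\frac{dh}{e^h-1}$, we obtain
$$\big(1-2M(v_1,h_1)\big)\tau\le\frac\tau I\log\frac1{M(v_0,h_0)}+4M(v_1,h_1).$$
For $h>0$, the torus quantity $M$ converges to its analogue on $\mathbb Z^d$, so this inequality holds on $\mathbb Z^d$. There $M(v_0,h_0)\ge\theta(v_0,T)>0$. Now let $h_0\to0$, then $h_1\to0$, then $v_0\downarrow v_*$. ∎

### 6.2 Convergence of the intersection graph

Let $d=3$. Rescale space by $\sqrt{T/3}$ and time by $T$. The killed walk then converges to standard Brownian motion with an $\mathrm{Exp}(1)$ lifetime. The density of roots becomes
$$\lambda(v,T)=v\kappa(T/3)^{3/2}\sim\tfrac2{\sqrt3}\,u\sqrt T.\tag{6.2}$$

**Lemma 6.2.** Suppose $T\to\infty$ and $\lambda(v,T)\to\lambda\in(0,\infty)$. Fix a ball. The rescaled walk $\eta$ and the rescaled fibers rooted in this ball can be coupled with their Brownian counterparts so that, with probability tending to one, corresponding paths are uniformly $o(1)$-close and the two intersection graphs coincide.

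*Proof.* Donsker's theorem gives a coupling in which the paths are close. Disjoint compact paths stay disjoint under small perturbations. So it suffices to show, for two of the independent killed walks $X,Y$, that
$$\lim_{\delta\to0}\limsup_{T\to\infty}P\big(0<\operatorname{dist}(X,Y)\le\delta\sqrt T\big)=0 .$$
We use a hittability argument of the kind in [La]. Extend both walks beyond their killing times.

The variational formula for capacity gives $\mathrm{Cap}(X[0,n))\ge n^2/\sum_{i,j<n}g(X_i-X_j)$, where $g$ is the Green function. The denominator has mean $O(n^{3/2})$. Hence there is $c_1>0$ such that a walk run until it has moved a large distance $\rho$ has capacity at least $c_1\rho$, with probability at least $1-4^{-17}$.

Up to an arbitrarily small probability, the killed walk $Y$ stays in a ball of radius $O(\sqrt T)$. Cover this ball by $O(\delta^{-3})$ balls $B(z,\delta\sqrt T)$. Put $\rho_j=4^j\delta\sqrt T$ and $k=\lfloor\frac12\log_4(1/\delta)\rfloor$.

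If $Y$ enters $B(z,\delta\sqrt T)$, let $Y^j$ be its piece between its next exits from $B(z,\rho_j)$ and from $B(z,2\rho_j)$, for $1\le j\le k$. Call $j$ *thick* if $\mathrm{Cap}(Y^j)\ge c_1\rho_j/2$. By the strong Markov property, the probability that at least half of the indices are not thick is at most $2^k4^{-17k/2}=O(\delta^4)$. So with probability $1-O(\delta)$, every ball that $Y$ enters has at least $k/2$ thick indices.

Condition on such a $Y$, and stop $X$ when it first comes within $\delta\sqrt T$ of the killed walk $Y$. At that time $X$ lies in $B(z,2\delta\sqrt T)$, for some $z$ whose ball the killed walk $Y$ has entered. For each thick $j$, the walk $X$ hits $Y^j$ between its exits from $B(z,\rho_j)$ and $B(z,\rho_{j+1})$ with conditional probability at least some $c_2>0$.

Thus, with probability at least $1-(1-c_2)^{k/2}$, the extended walks intersect before either leaves $B(z,4\sqrt{\delta T})$. This is an intersection of the killed walks unless one of them dies in that ball. In that case one walk ends within $8\sqrt{\delta T}$ of the other. The probability of this vanishes in the double limit, because Brownian motion does not hit an independent point. ∎

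### 6.3 Proof of Theorem 3

Let $\Theta(\lambda)$ be the probability that an independent killed Brownian motion from $0$ meets an infinite cluster of the Brownian model. Brownian paths in $\mathbb R^3$ are nonpolar, so $\Theta(\lambda)>0$ if and only if that model percolates.

By (I2), $\lambda(v_*(T),T)$ stays in a compact subset of $(0,\infty)$ for large $T$. Let $\lambda$ be its limit along a sequence $T_i\to\infty$.

*First, $\Theta(e^t\lambda)>0$ for every $t>0$.* Otherwise the Brownian cluster of the test path at intensity $e^t\lambda$ is almost surely finite. Lemma 6.2 and (5.1) then give $\theta(e^tv_*(T_i),T_i)\to0$, contradicting Lemma 6.1.

*Second, $\Theta(\lambda)=0$.* Suppose not. Let $\mathcal K$ be the union of the infinite Brownian clusters, and let $Z$ be an independent unkilled Brownian motion. The Poisson process is ergodic under translations. By the random ergodic theorem, the events $\{Z[j,j+1]\text{ meets }\mathcal K\}$, $j\ge0$, form a stationary ergodic sequence. They have positive probability, so $Z$ meets $\mathcal K$ almost surely.

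Given $\varepsilon>0$, choose $t$ with $P(Z[0,t]\cap\mathcal K=\emptyset)<\varepsilon/3$. Put
$$v_i=(1-1/T_i)\,v_*(T_i),\qquad \mathcal E=\{\gamma:\ \gamma_0=0,\ |\gamma|\ge tT_i,\ \gamma\subset\Lambda_{n_0}\}.$$
Choose $n_0$ so that $P_0(\eta\in\mathcal E\mid|\eta|\ge tT_i)\ge1/2$ for all large $i$. Then $P_0(\eta\in\mathcal E)\ge e^{-t}/3$ for all large $i$.

A connection to a given distance uses finitely many paths. So Lemma 6.2 gives $P(\eta\nleftrightarrow\Lambda_N^c\mid\eta\in\mathcal E)\le\varepsilon$ for each $N$ and all large $i$. By Proposition 5.1, the model percolates at $v_i<v_*(T_i)$ for large $i$, a contradiction.

The two statements show that $\lambda=\lambda_c$ and $\Theta(\lambda_c)=0$. Since every subsequential limit equals $\lambda_c$, (6.2) gives $\sqrt T\,u_*(T)\to\frac{\sqrt3}2\lambda_c$. The asymptotics of $T_c^\pm$ follow, because $u_*$ is bounded away from zero on bounded intervals. ∎

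## References

[AB] M. Aizenman, D. J. Barsky. Sharpness of the phase transition in percolation models. *Comm. Math. Phys.* 108 (1987).

[AG] M. Aizenman, G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. *J. Stat. Phys.* 63 (1991).

[B] L. Bowen. Finitary random interlacements and the Gaboriau–Lyons problem. *Geom. Funct. Anal.* 29 (2019).

[BCLRZ] Y. Bi, Z. Cai, X. Li, B. Ráth, Y. Zhang. Asymptotics for the percolation threshold of finitary random interlacements in four and higher dimensions. arXiv:2510.14734.

[BS] I. Benjamini, O. Schramm. Percolation beyond $\mathbb Z^d$, many questions and a few answers. *Electron. Commun. Probab.* 1 (1996).

[CPZ] Z. Cai, E. B. Procaccia, Y. Zhang. Continuity and uniqueness of percolation critical parameters in finitary random interlacements. arXiv:2109.11756.

[CXZ] Z. Cai, Y. Xiong, Y. Zhang. On (non-)monotonicity and phase diagram of finitary random interlacement. *Entropy* 23 (2021).

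[CZ1] Z. Cai, Y. Zhang. Some rigorous results on the phase transition of finitary random interlacement. arXiv:2101.08010.

[CZ2] Z. Cai, Y. Zhang. On the exact orders of critical value in finitary random interlacements. arXiv:2112.01136.

[EMP] D. Erhard, J. Martínez, J. Poisat. Brownian paths homogeneously distributed in space: percolation phase transition and uniqueness of the unbounded cluster. arXiv:1311.2907.

[GM] G. Grimmett, J. Marstrand. The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London A* 430 (1990).

[KN] G. Kozma, S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

[La] G. F. Lawler. Cut times for simple random walk. *Electron. J. Probab.* 1 (1996).

[Le] J. Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\mathbb Z^d$ in all dimensions $d\ge2$, in Lean 4/Mathlib. github.com/anthropics/formal-math (2026).

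[O] OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, github.com/openai/math (2026).

[Pei] Y. R. Pei. No infinite cluster at criticality for long-range percolation with fast-decaying interactions. arXiv:2611.01490.

[Pen] M. D. Penrose. On the spread-out limit for bond and continuum percolation. *Ann. Appl. Probab.* 3 (1993).

[PYZ] E. B. Procaccia, J. Ye, Y. Zhang. Percolation for the finitary random interlacements. arXiv:1908.01954.
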